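# Harnack inequality, quasi-isometries and surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what the parabolic Harnack inequality says about the topology of a manifold. Every closed $n$-manifold has a metric satisfying it with a constant that depends only on $n$. An open manifold has a complete metric satisfying it if and only if it has finitely many ends. The first statement follows from a geometric one: every closed connected $n$-manifold has a metric of bounded geometry that is quasi-isometric to a round $n$-sphere, with a constant depending only on $n$.

The proof controls regular maps to $\mathbb R^n$ through surgeries, and then takes a connected sum along a long curve.

*Keywords:* Harnack inequality, Poincaré inequality, bounded geometry, surgeries.

## 1. Introduction

Let $(M^n,g)$ be a complete connected Riemannian manifold, $n\ge2$. We write $V(x,r)$ for the volume of the ball $B=B(x,r)$ and $u_B$ for the mean of a function $u$ on it. Let $\mathcal H(M,g)\in[1,\infty]$ be the infimum of the constants $A$ such that
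$$V(x,2r)\le A\,V(x,r),\qquad \int_B|u-u_B|^2\le A\,r^2\int_B|\nabla u|^2 \tag{1.1}$$
for all $x$, $r$ and $u$. A. Grigor'yan [Gri91] and L. Saloff-Coste [SC92] proved that (1.1) is equivalent to the parabolic Harnack inequality and to two-sided Gaussian bounds for the heat kernel, the constants controlling one another. The number $\mathcal H(M,g)$ is scale invariant, and
$$\mathcal H(M)=\inf_g\mathcal H(M,g)$$
depends only on the smooth manifold. We ask which manifolds have finite $\mathcal H(M)$, and whether a bound on it restricts their topology.

The usual sufficient conditions for (1.1) do restrict the topology. One is nonnegative Ricci curvature [Bu82, LY86], which bounds the first Betti number. Another, due to S. Semmes [Se96], is Ahlfors $n$-regularity together with linear local contractibility. With fixed constants it allows only finitely many homotopy types of closed manifolds [Pe90]. In the other direction, nilpotent covers of closed manifolds give examples of infinite topological type [CSC95], and manifolds with several ends are treated in [GSC05]. On an arbitrary open manifold one can impose bounded geometry [Gre78] and prescribe the volume growth from a point [GP11], but this yields neither inequality in (1.1). As far as we know, the question had not been answered for general manifolds.

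**Theorem 1.2.** *Let $M$ be a connected manifold of dimension $n\ge2$.*

1. *If $M$ is closed, then $\mathcal H(M)\le c(n)$, where $c(n)$ depends only on $n$.*
2. *If $M$ is open, then $\mathcal H(M)<\infty$ if and only if $M$ has finitely many ends.*

*The metrics can be taken of bounded geometry.*

*Bounded geometry* means that the metric is complete, with $|\mathrm{Rm}|\le1$ and injectivity radius at least $1$. A map $\varphi$ is a *$C$-quasi-isometry* if its image is $C$-dense and $C^{-1}d(x,y)-C\le d(\varphi x,\varphi y)\le C\,d(x,y)+C$. The closed case follows from a stronger result.

**Theorem 1.3.** *There is a constant $C(n)$ such that every closed connected $n$-manifold carries, for all sufficiently large $R$, a metric of bounded geometry that is $C(n)$-quasi-isometric to the round $n$-sphere of radius $R$.*

Thus uniform control at the unit scale and at all larger scales says nothing about the diffeomorphism type. For $n\geq 3$, Gromov–Hausdorff approximation of a sphere by metrics on a given manifold follows from the work of S. Ferry and B. Okun [FO95], but without such local control.

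**Corollary 1.4.** *The metrics of Theorem 1.3 satisfy the following, with constants depending only on $n$:*

- $V(x,r)\asymp r^n$ *for* $r\le\operatorname{diam}M$;
- $\int_B|u-u_B|\le Cr\int_B|\nabla u|$ *on every ball of radius $r$;*
- $\lambda_l(M,g)\asymp(l/\operatorname{Vol}M)^{2/n}$ *for every $l\ge1$, where $\lambda_l$ is the $l$-th positive eigenvalue of the Laplacian.*

The first step toward Theorem 1.3 is to map $M$ to $\mathbb R^n$ without concentrating volume. Let $M^n\subset\mathbb R^N$ be a closed submanifold. Adapting a term of G. David and S. Semmes [DS93], we call $F:\mathbb R^N\to\mathbb R^n$ *$A$-regular on $M$* if it is $1$-Lipschitz and
$$\operatorname{Vol}\big(M\cap F^{-1}(B(y,r))\big)\le A\,r^n\qquad\text{for all } y\in\mathbb R^n,\ r>0. \tag{1.5}$$

**Theorem 1.6.** *For $n\ge3$ there is a constant $A(n)$ such that every closed connected $n$-manifold has an embedding in $\mathbb R^{2n+3}$ and an $A(n)$-regular map on it.*

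This is a metric counterpart of M. Gromov's maps to $\mathbb R^n$ with boundedly many points in each fibre [Gro10]. To prove it we reduce, by cobordism theory, to thin surgeries of codimension at least two, as P. Jammes did for the conformal volume [Ja08].

Section 2 passes from quasi-isometries to (1.1) and treats surfaces. Section 3 treats closed manifolds of higher dimension, and Section 4 open ones. We do not know whether every one-ended $n$-manifold, $n\geq 3$, has a metric of bounded geometry quasi-isometric to $\mathbb R^n$.

## 2. Dimension 2

We start with two lemmas valid in every dimension. For $k\ge1$, consider the convex horn
$$H=\{(w,t)\in\mathbb R^{k-1}\times[1,\infty):\ 0\le w_i\le t^{1/k}\}.$$
Let $H_m$ be the union of $m$ copies of $H$ glued along the face $\Phi=\{t=1\}$, with its length metric and Lebesgue measure. The first lemma is an instance of the phenomenon studied in [GSC05].

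**Lemma 2.1.** *At radii $r\ge1$, the space $H_m$ is volume doubling and satisfies $\int_B|u-u_B|^2\le Cr^2\int_{CB}|\nabla u|^2$, with $C=C(k,m)$.*

**Proof.** Balls of $H$ are convex, so $H$ satisfies (1.1) [PW60]. This settles balls that stay away from $\Phi$.

Fix $o\in\Phi$ and let $B_r$ be the ball about $o$ in one copy of $H$. For $r\ge1$ its volume is comparable to $r^\beta$, where $\beta=2-1/k<2$. If $B(x,2r)$ meets $\Phi$, doubling in $H$ shows that $B(x,r)$ and $B(x,2r)$ both have volume comparable to $r^\beta$. So $H_m$ is doubling.

For $s\geq1$, the Poincaré inequality in $H$ gives
$$|u_{B_{2s}}-u_{B_s}|\le Cs^{1-\beta/2}\|\nabla u\|_{L^2(B_{2s})}.$$
Sum over dyadic $s$, using $\beta<2$, and compare $u_{B_k}$ with the mean $u_\Phi$ by the trace inequality. This gives
$$\int_{B_r}|u-u_\Phi|^2\le Cr^2\int_{B_r}|\nabla u|^2\qquad(r\ge k).$$
Now add over the $m$ copies. Every ball of radius $r\ge1$ meeting $\Phi$ lies in $B(o,Cr)$, so the lemma follows. ∎

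The second lemma is the discretization argument of M. Kanai [Ka85] and of T. Coulhon and L. Saloff-Coste [CSC95]. We recall the proof because the uniformity of the constants matters here.

**Lemma 2.2.** *Let $X^n$ have bounded geometry, and let $\varphi:X\to Y$ be a $C_0$-quasi-isometry, where $Y$ is $H_m$ or a round $n$-sphere of radius $R\ge1$. Then $X$ satisfies (1.1). In the second case, $V(x,r)\asymp\min(r,R)^n$ and the $L^1$ Poincaré inequality also holds. The constants depend only on $n$ and $C_0$, and in the first case on $k$ and $m$.*

**Proof.** Let $p=2$, or $p\in\{1,2\}$ if $Y$ is a sphere. On balls of $X$ of bounded radius, we have $V(x,r)\asymp r^n$ and Buser's $L^p$ Poincaré inequality [Bu82].

Let $\mathcal A\subset Y$ be a maximal $1$-separated set, and choose $x_a\in X$ with $d(\varphi(x_a),a)\le C_0$ for $a\in\mathcal A$. For a bounded radius $\rho$, the balls $B_a=B(x_a,\rho)$ cover $X$, and any fixed dilates of them have bounded overlap. Counting points of $\mathcal A$ and using doubling in $Y$, we get $V(x,r)\asymp\operatorname{Vol}B(\varphi(x),r)$ for $r\ge1$. This proves the statements about volume.

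Take a uniformly Lipschitz partition of unity $(\chi_a)$ on $Y$, with $\chi_a$ supported in $B(a,2)$ and equal to $1$ on $B(a,1/4)$. Put $v=\sum u_{B_a}\chi_a$. For a bounded radius $\rho'$ and any constant $c$, Buser's inequality gives
$$\int_{B(a,1)}|\nabla v|^p\le C\int_{B(x_a,\rho')}|\nabla u|^p,$$
$$\int_{B_a}|u-c|^p\le C\int_{B_a}|\nabla u|^p+C\int_{B(a,1/4)}|v-c|^p .$$
Sum over $a$ and apply the Poincaré inequality of $Y$ to $v$. For every ball $B\subset X$ of radius $r\ge1$, we obtain
$$\int_B|u-u_B|^p\le Cr^p\int_{CB}|\nabla u|^p.$$
In a doubling geodesic space, $CB$ can be replaced by $B$ at the cost of a controlled constant [HK00]. ∎

Hence Theorem 1.3 implies Theorem 1.2(1) and the first two assertions of Corollary 1.4. For the third, note that a maximal $r$-separated set has $\asymp\operatorname{Vol}M/r^n$ points when $r\le\operatorname{diam}M$. Test functions supported in $l+1$ disjoint balls of radius $\asymp(\operatorname{Vol}M/l)^{1/n}$ give the upper bound on $\lambda_l$. For the lower bound, cover $M$ with bounded overlap by at most $l$ balls of radius $r\asymp(\operatorname{Vol}M/l)^{1/n}$. By (1.1), a function with mean zero on each of them has Rayleigh quotient at least $c/r^2$.

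The condition in Theorem 1.2(2) is necessary. Suppose the complement of a closed ball about $o$ has $m$ unbounded components. For large $r$, choose in each a point $x_i$ at distance $r$ from $o$. The balls $B(x_i,r/2)$ are disjoint and lie in $B(o,2r)$. By doubling, each has volume at least $A^{-3}V(o,2r)$. So $m\le A^3$.

Now let $n=2$. A closed connected surface is a sphere with handles or cross-caps. On a large round sphere, choose the required number of unit discs, at mutual distance at least $10$. Flatten the metric near each disc, and replace the disc by a fixed punctured torus or Möbius band whose metric matches near the boundary. After multiplication by a universal constant, the metric has bounded geometry and is uniformly quasi-isometric to the sphere. This proves Theorem 1.3 for surfaces.

A surface with $m$ ends is a compact surface with $m$ half-cylinders attached. Each half-cylinder can be taken to be plain, or to carry infinitely many handles, or infinitely many cross-caps [Ri63]. With periodic metrics on these ends, the surface is quasi-isometric to $H_m$ with $k=1$. Lemma 2.2 then gives Theorem 1.2(2) for surfaces.

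## 3. Closed manifolds of dimension at least 3

### Regular maps and surgeries

Put $N=2n+3$. In this subsection, $C$ denotes constants depending only on $n$. We call $F$ *$A$-regular at scales $\ge\delta$* if it is $1$-Lipschitz and (1.5) holds for $r\ge\delta$.

A small angle $\eta=\eta(n)$ will be fixed in the next proof. A compact submanifold $Y\subset\mathbb R^N$, possibly with boundary, is *$\delta$-flat* if, for each $x\in Y$, all chords of $Y\cap B(x,N\delta)$ make an angle at most $\eta$ with $T_xY$. If $Y$ is closed and $n$-dimensional, we also require that $Y\cap B(x,\delta)$ have at least half the volume of a Euclidean $n$-ball of radius $\delta$. Every compact submanifold is $\delta$-flat for all small $\delta$.

The following lemma is a quantitative general position argument, of the kind used in [GG12].

**Lemma 3.1.** *Let $M$ be a closed $\delta$-flat $n$-submanifold, and $D$ a compact $\delta$-flat submanifold of dimension less than $n$, possibly empty. Suppose $F$ is $A$-regular on $M$ at scales $\ge\delta$. Then there are a map $G$ that is $CA$-regular on $M$, and a finite cover of $D$ by compact sets $D_\sigma$, such that:*

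1. $|G(x)-G(x')|\ge|x-x'|/C$ *for* $x,x'\in D_\sigma$;
2. *each point of $\mathbb R^n$ lies in at most $C$ of the sets $G(D_\sigma)$.*

**Proof.** Take the standard periodic triangulation of $\mathbb R^N$ with vertex set $\delta\mathbb Z^N$. Let $G_0$ be affine on each simplex, with
$$G_0(v)=F(v)+\delta\xi_v$$
at the vertices, where the $\xi_v$ are independent and uniform in $[0,1]^n$. For some $L=L(n)$ and all $\xi$, the map $G_0$ is $L$-Lipschitz and $|G_0-F|\le L\delta$.

For each $N$-simplex $\sigma$ meeting $M$, choose a tangent plane $P$ of $M$ at a point of $\sigma$. For each one meeting $D$, choose an $n$-plane $P$ containing a tangent plane of $D$ at a point of $\sigma$.

The determinant of the restriction of $dG_0|_\sigma$ to $P$ is a polynomial in the $\xi_v$, $v\in\sigma$. It is not identically zero, since $dG_0|_\sigma$ ranges over all linear maps when the $\xi_v$ range over $\mathbb R^n$. The simplices have finitely many shapes, and the contribution of $F$ is bounded. So these polynomials lie in a compact set of nonzero polynomials depending only on $n$. The probability that the determinant has modulus less than $c$ therefore tends to $0$ with $c$, uniformly.

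Each such event is independent of the family of all but $C$ of the others. Recall the Lovász local lemma [EL75]: finitely many events of probability at most $p$, each independent of all but $d\geq1$ others, can be avoided with positive probability if $4pd\le1$. Hence, for some $c=c(n)>0$, with positive probability all the determinants have modulus at least $c$.

The least singular values are then at least $cL^{1-n}$. Fix $\eta\le 1/10$ with $L\eta\le cL^{1-n}/2$. Then
$$|G_0(x)-G_0(x')|\ge|x-x'|/C \tag{3.2}$$
on each $M\cap\sigma$ and on each $D_\sigma=D\cap\sigma$.

Property 2 holds almost surely. Indeed, among any $C$ simplices there are $n+1$ with no common vertices, say $\sigma_0,\dots,\sigma_n$. Adding a vector $\tau_i$ to all the $\xi_v$ with $v\in\sigma_i$ translates $G_0(D_{\sigma_i})$ by $\delta\tau_i$. The $(\tau_0,\dots,\tau_n)$ for which the translates have a common point form a Lipschitz image of $\mathbb R^n\times\prod D_{\sigma_i}$. This set has dimension at most $n+(n+1)(n-1)<n(n+1)$, so it is negligible, and Fubini's theorem applies.

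Fix $\xi$ with both properties. By (3.2) and flatness, each set $M\cap\sigma\cap G_0^{-1}B(y,r)$ has volume at most $C\min(r,\delta)^n$. If it contains a point $x$, then
$$M\cap B(x,\delta)\subset F^{-1}B\big(y,r+(L+1)\delta\big).$$
As $\sigma$ varies, the sets on the left have bounded overlap and volume at least $\delta^n/C$. So at most $CA(r+\delta)^n/\delta^n$ simplices contribute, and the total volume is at most $CAr^n$. Take $G=G_0/L$. ∎

In particular, every closed $n$-submanifold has an $A$-regular map for some $A$: apply the lemma to $F=0$. We now follow the constant through surgeries. Its change does not depend on the number of handles or on how they are attached.

**Proposition 3.3.** *Let $W^{n+1}\subset\mathbb R^N$ be a submanifold, and $M$ a closed two-sided hypersurface in its interior, with an $A$-regular map. Attach to $M$, inside $W$ and on one side, finitely many disjoint handles of the same index $j+1\le n-1$. Then the resulting hypersurface is isotopic in $W$ to one that has a $C(A+1)$-regular map.*

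**Proof.** Let $D$ be the union of the cores, arranged to meet $M$ orthogonally along $\partial D$. Apply Lemma 3.1 with $\delta$ small to obtain $G$. By property 2 and compactness, there is $r_0>0$ such that every ball of radius $r_0$ meets at most $C$ of the sets $G(D_\sigma)$.

Let $t$ be the signed distance to $M$ in $W$, positive on the side of the handles. Let $s$ be the distance in $W$ to a slight extension of $D$ across $M$. Fix a smooth curve $\Gamma$ in the $(s,t)$-plane, made of the half-lines $\{s=1,t\ge1\}$ and $\{s\ge2,t=0\}$ joined by a convex arc.

For small $\varepsilon$, define $\widetilde M$ as follows. Near $\partial D$ it is given by $(s,t)\in\varepsilon\Gamma$. Along the rest of $D$ it is the tube $s=\varepsilon$. Elsewhere it is $M$. This hypersurface is in the required isotopy class.

Magnify $\widetilde M$ by $1/\varepsilon$ about any of its points, and let $\varepsilon\to0$. Every subsequential smooth limit is congruent to a plane, to $\mathbb R^{j+1}\times S^{n-j-1}$, or to
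$$\{(x,z,t)\in\mathbb R^j\times\mathbb R^{n-j}\times\mathbb R:\ (|z|,t)\in\Gamma\}.$$
These models depend only on $n$ and $j$. So there is $\theta=\theta(n)\in(0,1)$ such that, for small $\varepsilon$, the hypersurface $\widetilde M$ is $\theta\varepsilon$-flat and has volume at most $C\varepsilon^n$ in every ball of radius $\varepsilon$.

Assume also that $4\varepsilon\le r_0$. The set $\widetilde M\setminus M$ lies within $3\varepsilon$ of $D$. So its part in $G^{-1}B(y,\varepsilon)$ lies within $3\varepsilon$ of $D\cap G^{-1}B(y,4\varepsilon)$. By property 1 and the choice of $r_0$, this last set is a union of at most $C$ sets of diameter at most $C\varepsilon$. Therefore
$$\operatorname{Vol}\big(\widetilde M\cap G^{-1}B(y,\varepsilon)\big)\le C(A+1)\varepsilon^n\qquad\text{for all }y.$$
Covering by balls of radius $\varepsilon$ shows that $G$ is $C(A+1)$-regular on $\widetilde M$ at scales $\ge\theta\varepsilon$. Apply Lemma 3.1 again, with $\delta=\theta\varepsilon$ and $D=\emptyset$. ∎

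The proposition excludes handles of index $n$. We remove them as in [Ja08, Proposition 3.2], keeping count of the number of stages.

**Proposition 3.4.** *There are finitely many closed $n$-manifolds $P_i$ with the following property. Every closed connected $n$-manifold $M$ is obtained from a disjoint union $M_0$ of copies of the $P_i$ in at most $n$ stages. Each stage attaches disjoint handles of a single index between $1$ and $n-1$.*

**Proof.** By Thom [Th54], the unoriented cobordism group is finite and the oriented one is finitely generated. Take for the $P_i$ the sphere, representatives of all unoriented classes, and generators of the oriented group.

There is then a connected cobordism from some nonempty union $M_0$ to $M$, oriented if $M$ is orientable. It has a handle decomposition ordered by index, with no handles of index $0$ or $n+1$ [Ko93]. Let $M'$ be the level just below the $n$-handles. Read backwards, $M'$ is obtained from $M$ by attaching $1$-handles.

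Choose disjoint circles in $M'$, one for each $1$-handle, crossing its belt sphere once and missing the other belt spheres. We may take them orientation preserving. This is automatic in the oriented case. Otherwise $M$ contains an orientation reversing loop, which we add where necessary. The circles then have trivial normal bundles, and $2$-handles attached along them cancel the $1$-handles. Thus a last stage, of index $2\le n-1$, leads from $M'$ to $M$. ∎

**Proof of Theorem 1.6.** Embed each $P_i$ in the unit ball of $\mathbb R^N$, and fix a regular map $F_i$ on it with $F_i(0)=0$. Embed $M_0$ by translating its $l$-th piece by $10le_1$. On that piece, put
$$F(x)=F_i(x-10le_1)+10le_1.$$
This map is $2$-Lipschitz on $M_0$. Extend it to $\mathbb R^N$ by Kirszbraun's theorem and divide by $2$. A ball of radius $r$ meets the images of at most $C(1+r)$ pieces, so the result is $C$-regular on $M_0$.

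Let $W$ be the trace of the stages in Proposition 3.4, with collars added at both ends. Since $N=2\dim W+1$, the embedding of $M_0$ extends to $W$. Apply Proposition 3.3 at most $n$ times, each time moving the remaining handles by the ambient isotopy. ∎

### Connected sums along curves

Let $\mathcal B_j$ be the class of complete $n$-manifolds, not necessarily connected, with injectivity radius at least $1$ and $|\nabla^i\mathrm{Rm}|\le1$ for $0\le i\le j$. A *chain* is a finite sequence of points. A countable family of chains is *$L$-bounded* if consecutive terms are at distance at most $L$, and every unit ball contains at most $L$ terms of the whole family, counted with multiplicity.

We shall obtain chains as follows. Suppose any two points of a bounded set $Z$ can be joined in $Z$ by steps of bounded length. Join nearby points of a maximal $1$-separated subset of $Z$ to get a connected graph of bounded degree, and walk around a spanning tree. This gives an $L$-bounded chain that is $1$-dense in $Z$, with $L$ depending only on $n$ and the step length. We call it a *tour* of $Z$.

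**Proposition 3.5.** *Let $X\in\mathcal B_{j+10}$, $n\ge3$, carry an $L$-bounded family of chains, grouped in pairs $(x_i),(y_i)$ of equal length. Let $\widehat X$ be $X$ with a unit segment added from $x_i$ to $y_i$, for every pair and every $i$. Form $X'$ by performing one connected sum for each pair, between the components containing its two chains. Then, for a suitable locally finite choice of the balls used in these sums, $X'$ has a metric in $\mathcal B_j$ that is $C(n,j,L)$-quasi-isometric to $\widehat X$ on each component.*

Thus a single connected sum produces arbitrarily many shortcuts.

**Proof.** All constants now depend only on $n$, $j$ and $L$. Insert a fixed number of points between consecutive terms, so that all steps are at most $1/100$. Index the two chains of a pair by $0\le i\le m$, and repeat their end terms at $i=-1$ and $i=m+1$.

*The curves.* We treat the chains one after another. We replace each term $x_i$ in turn by a point $p_i\in B(x_i,1/100)$, and draw the geodesic segment $[p_{i-1},p_i]$. For constants $0<a\ll b\ll1$, we require:

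- $p_i$ is at distance at least $b$ from everything drawn before;
- $[p_{i-1},p_i]$ makes an angle at least $a$ with the preceding segment, and is at distance at least $a$ from all other earlier segments.

Only boundedly many earlier segments come within distance $1$. The first condition therefore excludes a set of points $p_i$ of volume at most $Cb$. The other earlier segments in the second condition are at distance at least $b$ from $p_{i-1}$. The directions at $p_{i-1}$ pointing to their $a$-neighbourhoods lie within $Ca/b$ of curves in $S^{n-1}$ of total length at most $C/b$. Since $n\ge3$, the second condition excludes a volume at most $Ca/b^2$. Choosing $b$ and then $a$ small, we can always continue.

Round each corner in normal coordinates, within distance $a/10$ of the vertex, using a model arc that depends smoothly on the angle. We obtain curves $c:[-1,m+1]\to X$ with $d(c(i),x_i)\le1$. Their speeds are bounded below, their derivatives up to order $j+5$ are bounded above, and
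$$d(c(s),c(t))\ge\min(|s-t|,1)/C.$$
Distinct curves are at distance at least $1/C$.

*The necks.* Let $e_1,\dots,e_{n-1}$ be a parallel normal frame along $c$, and put $E(t,z)=\exp_{c(t)}\sum z_le_l(t)$. For a small constant $\tau$, these maps embed $[-\tfrac12,m+\tfrac12]\times B^{n-1}(3\tau)$, with disjoint images. The pulled-back metrics are uniformly equivalent to the Euclidean one and bounded in $C^{j+2}$.

Fix a smooth convex function $\kappa\ge0$ vanishing exactly on $(-\infty,0]$, and put
$$\rho(t,z)=\tau^{-2}\big(|z|^2+\kappa(-t)+\kappa(t-m)\big).$$
For $\tau$ small, $\{\rho\le4\}$ lies inside the domain of $E$. Using a cutoff, make the metric Euclidean on $\{\rho\le3\}$ in each of these charts.

Fix a smooth nondecreasing function $\beta$ with $\beta(s)=s-1$ for $s\le3/2$ and $\beta(s)=1$ for $s\ge2$. For each pair of curves, with charts $E$ and $E'$, replace the two copies of $\{\rho\le3\}$ by the hypersurface
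$$\{(t,z,w)\in\mathbb R^{n+1}:\ \rho\le3,\ w^2=\beta(\rho)\},$$
whose two sheets are flat near $\rho=3$.

The set $\{\rho\le1\}$ is a smooth convex body, hence a ball. We have removed its images under $E$ and $E'$ and glued the boundaries by $E'E^{-1}$. This is a connected sum. The local geometry of the necks does not depend on $m$, so the new metric is in $\mathcal B_j$ after multiplication by a constant.

*The quasi-isometry.* Both $X'$ and $\widehat X$ are length spaces. It is enough to give maps in both directions that are inverse up to bounded distance and send nearby points to points at bounded distance.

Map $X'$ to $\widehat X$ by forgetting $w$ on each sheet. Two nearby points on opposite sheets go near some $x_i$ and $y_i$, which are joined in $\widehat X$.

In the other direction, send each point of a removed ball to a nearest point of its boundary, and collapse each added segment to an end. The part of that boundary over an interval of bounded length in $t$ is connected and has bounded intrinsic diameter, because $n\ge3$. So nearby points of $X$ go to points at bounded distance. The images of $c(i)$ and of its partner are at bounded distance through the neck, and hence so are those of $x_i$ and $y_i$. ∎

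By the disc theorem [Ko93], a connected sum with $S^n$ does not change the diffeomorphism type, whichever smooth balls are used.

**Proof of Theorem 1.3.** Take $M\subset\mathbb R^N$ and $F$ from Theorem 1.6. Rescale both so that $M\in\mathcal B_{10}$. This does not change $A(n)$. For all large $R$, the round sphere $S$ of radius $R$ is in $\mathcal B_{10}$, and a Euclidean ball containing $F(M)$ embeds in it with bi-Lipschitz constant $2$. We regard $F$ as a map to $S$.

Let $(x_i)$ be a tour of $M$, and put $y_i=F(x_i)$. The balls of radius $1/2$ about the distinct $x_i$ are disjoint and have volume bounded below. By (1.5), a unit ball of $S$ contains boundedly many of the $y_i$. So the two chains are $L(n)$-bounded in $X=M\sqcup S$.

The map $\widehat X\to S$ equal to $F$ on $M$ and to the identity on $S$, and constant on each added segment, is uniformly Lipschitz. It moves every point a bounded distance, because the tour is dense in $M$. Hence $\widehat X$ is uniformly quasi-isometric to $S$. Proposition 3.5 gives the required metric on $M\#S\cong M$. ∎

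## 4. Open manifolds of dimension at least 3

Let $M$ have $m<\infty$ ends, and put $k=2n+2$. By Lemma 2.2, it remains to find a metric of bounded geometry on $M$ that is quasi-isometric to $H_m$.

Let $\Lambda=H\cap\mathbb Z^k$, with edges between nearest neighbours. This graph is quasi-isometric to $H$. For integers $1\le t\le t'$, let $\Lambda[t,t']$ be its part with last coordinate between $t$ and $t'$.

**Lemma 4.1.** *For all $t\le t'$, the sphere $S^n$ has a metric in $\mathcal B_{20}$ that is $C(n)$-quasi-isometric to $\Lambda[t,t']$.*

**Proof.** Start with one round sphere of fixed size, in $\mathcal B_{10k+20}$, for each vertex. Suppose that, for some $1\le d\le k$, we have a sphere for each slice obtained by fixing the last $k-d+1$ coordinates. These slices are cubical grids.

Consider two slices that differ by one in the $d$-th coordinate. A translate of one is contained in the other. A Hamiltonian path of the smaller slice and its translate give a pair of chains in the two spheres. Each sphere receives at most two chains.

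Apply Proposition 3.5 to all these pairs at once. The added segments correspond to the edges in direction $d$, and each new component is a finite connected sum of spheres. After $k$ steps we obtain the lemma. ∎

**Proof of Theorem 1.2(2).** We describe the construction on one end, and perform it on all of them.

*Embedding the end in the horn.* The end has a basis of closed neighbourhoods $U=U_1\supset U_2\supset\cdots$, containing no other end, that are connected manifolds with compact connected boundaries $\Sigma_i$. (Boundary components can be joined by tubes, since $n\ge3$.) The region $V_i$ between $\Sigma_i$ and $\Sigma_{i+1}$ is then compact and connected.

Embed $U$ in $\mathbb R^k$ so that $V_i\subset(0,1)^{k-1}\times[i,i+1]$, and so that $U$ is a vertical cylinder over $\Sigma_i$ near height $i$. Choose increasing factors $\mu_i$ so large that $\mu_iV_i$, and the cylinders over $\mu\Sigma_i$ and $\mu\Sigma_{i+1}$ for $\mu\ge\mu_i$, are close to planes in $C^{30}$ on every ball of radius $10$ centred on them.

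Place the pieces $\mu_iV_i$ successively along the $t$-axis, starting high enough that the first one lies in $H$. Join them by necks
$$\{(\mu(t)w,t):w\in\Sigma_{i+1}\}.$$
Along such a neck, keep $\mu(t)=\mu_i$ until $t^{1/k}\ge\mu_{i+1}$. Then increase $\mu(t)$ to $\mu_{i+1}$, slowly enough to preserve the closeness to planes.

This embeds $U$ properly in $H$, with bounded volume in every unit ball of $\mathbb R^k$. Extend the induced metrics over the compact remainder of $M$. After multiplication by a constant, $M\in\mathcal B_{20}$. Choose integer heights $t_1<t_2<\cdots$, with $\partial U$ at height $t_1$ and the others in the successive necks. The part $U[i]$ of $U$ between heights $t_i$ and $t_{i+1}$ is connected.

*First gluing.* Let $Q_i$ and $Y_i$ be the spheres given by Lemma 4.1 for $\Lambda[t_i,t_i]$ and $\Lambda[t_i,t_{i+1}]$. Use Proposition 3.5, with chains of one term, to attach $Q_i$ to $M$ at a point of height $t_i$ and at the corresponding point of $Q_i$. We obtain $M'\in\mathcal B_{10}$, diffeomorphic to $M$.

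Let $Z_i\subset M'$ be the set corresponding to $Q_i\cup U[i]\cup Q_{i+1}$. Its points can be joined within it by steps of bounded length. It has a natural map to $\Lambda[t_i,t_{i+1}]$. This map sends nearby points to points at bounded distance, and the preimage of each vertex is covered by boundedly many unit balls. These bounds are independent of $i$.

*Second gluing.* Pair a tour of $Z_i$ with its image in $Y_i$. By the preceding bounds, these chains form an $L$-bounded family for some $L$. Proposition 3.5 gives $M''\in\mathcal B_0$. It is a locally finite connected sum of $M'$ with spheres, each attached once, so it is diffeomorphic to $M$.

In $M''$, every point of $Z_i$ is at bounded distance from the corresponding point of $Y_i$. In particular, corresponding points of $Y_{i-1}$ and $Y_i$ over the slice $\Lambda[t_i,t_i]$ are at bounded distance from each other, since both are near $Q_i$.

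The maps $\Lambda[t_i,t_{i+1}]\to Y_i$ thus fit together, up to bounded distance, and send adjacent vertices to points at bounded distance. They give a coarse inverse of the natural map from this end of $M''$ to $\Lambda\cap\{t\ge t_1\}$, which is itself coarsely Lipschitz. Each end is therefore quasi-isometric to $H$, and $M''$ is quasi-isometric to $H_m$. ∎
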